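\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=black,citecolor=black]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{coro}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[theorem]{Definition}
\newtheorem{assump}[theorem]{Assumption}
\numberwithin{equation}{section}

\newcommand{\al}{\alpha}
\newcommand{\be}{\beta}
\newcommand{\ep}{\varepsilon}
\newcommand{\si}{\sigma}
\newcommand{\om}{\omega}
\newcommand{\Om}{\Omega}
\newcommand{\La}{\Lambda}
\newcommand{\dive}{\operatorname{div}}
\newcommand{\curl}{\operatorname{curl}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\LL}{\mathcal L}
\newcommand{\cF}{\mathcal F}
\newcommand{\cS}{\mathcal S}
\newcommand{\cG}{\mathcal G}
\newcommand{\cM}{\mathcal M}
\newcommand{\cI}{\mathcal I}
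\newcommand{\hh}{\mathfrak h}

\title[Slightly compressible planar fluids]{Motion of slightly compressible
fluids in a planar domain: long-time existence and exponentially small sound}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study an inviscid barotropic fluid with large sound speed $\sqrt k$ in a
bounded planar domain or a flat torus. We show that nearly incompressible
motions stay regular for a time of order $\sqrt k$, and that this order is sharp
on the torus. Our main result goes past that time. If the boundary and the
pressure law are analytic, every solenoidal velocity field determines a balanced
state, and a motion issuing from a balanced state stays regular for a time of
order $k^{13/24}$. Throughout, it lies within $\exp(-k^{1/24}/2)$ of the balanced
state determined by its own solenoidal part. The constants depend on the
vorticity only through its maximum.
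\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Disconzi and Ebin \cite{DE} studied an inviscid fluid in a bounded domain when
the sound speed $\sqrt k$ is large. They proved that on a fixed time interval
its motion is near an incompressible one, provided the initial divergence is
$O(k^{-1/2})$ and the initial density is $1+O(k^{-1})$. They also found that the
density is smoother than the velocity, and they constructed successive
approximations which begin with the incompressible motion and the sound that it
causes. In the plane the incompressible motion exists for all time. This leaves
two questions, the first of which is raised in \cite[\S3.2]{DE}. For how long
does the compressible motion exist? How much sound must the vortices produce
during that time?

Comparison with the incompressible motion says little about either question. Its
vorticity gradient can grow at a double exponential rate \cite{KS}, and estimates
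that involve this gradient stop at times of order $\log\log k$.

We prove two theorems. The first says that data of the kind considered in
\cite{DE} give a regular motion for a time of order $\sqrt k$. This is the time
that the sound waves allowed by those data need in order to form shocks. The
second, which is our main result, says that these waves can be removed and that
the vortices create almost no new ones. The density and the gradient part of the
velocity then remain functions of the solenoidal part, up to an exponentially
small error, for a time which exceeds $\sqrt k$ by a power of $k$. Such a
relation is often called a slow manifold.

The proof has two parts. In section \ref{estimates} we show that three material
derivatives of the solution grow at most like $\exp(Ct/\sqrt k)$, with no
derivative of the vorticity entering $C$. Since the velocity is not uniformly
Lipschitz, this needs a multiplier, which we obtain from an elliptic system. In
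section \ref{balanced} we construct the balanced state, and show that the $L^2$
distance from it grows at the same slow rate, up to an exponentially small
source. Interpolation between the two estimates closes the argument in section
\ref{proofs}. The first part uses Euler coordinates and the second uses Lagrange
coordinates.

\section{Equations of Fluid Motion}

Let $\Om\subset\mathbb R^2$ be a bounded connected domain with smooth boundary
and outward normal $\nu$. We also allow a flat torus, in which case all
statements about $\partial\Om$ are void. The pressure is $p_k=k\Pi(\rho)$, where
$\Pi$ is smooth near $1$ and $\Pi'(1)=1$. For a motion with velocity $u$ and
density $\rho$ put
\[
f=\log\rho,\qquad c^2=\Pi'(\rho),\qquad h=\int_1^\rho\frac{\Pi'(s)}s\,ds,
\qquad D=\partial_t+u\cdot\nabla .
\]
We write $(\nabla y)_{ij}=\partial_jy^i$, $y^\perp=(-y^2,y^1)$, and
\[
A=\nabla u,\qquad \si=\dive u,\qquad \om=\curl u,\qquad\text{so that}\quad
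(A-A^T)y=\om y^\perp .
\]
The equations of motion are
\begin{equation}\label{euler}
Du=-k\nabla h,\qquad Df=-\si,\qquad u\cdot\nu=0\ \text{ on }\partial\Om .
\end{equation}
Here $\nabla h=c^2\nabla f$ and $Dh=-c^2\si$. Differentiating gives
$D\om=-\si\om$ and
\begin{equation}\label{second}
D^2f=k\Delta h+\tr A^2,\qquad D^2u=k\big(\nabla(c^2\si)+A^T\nabla h\big).
\end{equation}
We use these formulas to define $Du$, $D^2f$ and $D^2u$ for initial data as well.

Let $d$ be a smooth function equal to the signed distance near $\partial\Om$
(and zero on the torus). Extend $\nu$ as $\nabla d$, and put
$S(a,b)=-\nabla^2d(a,b)$. A field is \emph{tangent} if its normal component
vanishes on $\partial\Om$. For tangent $a,b$ we have
$\nu\cdot(\nabla b)a=S(a,b)$ on $\partial\Om$. The compatibility conditions up to
order two are
\begin{equation}\label{compat}
u\cdot\nu=0,\qquad Du\cdot\nu=S(u,u),\qquad
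D^2u\cdot\nu=3S(u,Du)-\nabla^3d(u,u,u).
\end{equation}

Let $Q$ be the orthogonal projection onto gradients. Then $P=I-Q$ projects onto
the divergence free tangent fields, which we call solenoidal. We set
\[
v=Pu,\qquad z=Qu,\qquad H=\nabla z .
\]
From \eqref{euler} we get $\partial_tv=-P(\om u^\perp)$.

We shall use the Lie derivatives of one-forms and of vector densities,
\[
\LL y=Dy+A^Ty,\qquad \LL^*y=Dy-Ay+\si y,\qquad
\Sigma=\LL-\LL^*=A+A^T-\si I .
\]
They satisfy
\begin{gather*}
\LL\nabla g=\nabla Dg,\qquad \LL^*(y^\perp)=(\LL y)^\perp,\qquad
\LL(y^\perp)=(\LL^*y)^\perp,\\
(D+\si)(y\cdot y')=\LL^*y\cdot y'+y\cdot\LL y' .
\end{gather*}
Since $\frac d{dt}\int g=\int(D+\si)g$, it follows that $P\LL Q=0$ and
$Q\LL^*P=0$. Hence
\begin{align}
DQy-QDy&=-P(A^TQy)-Q((A-\si)Py),\label{comm}\\
\LL Qy&=Q\LL y-Q(\Sigma Py)=Q\LL^*y+Q(\Sigma Qy).\label{LQ}
\end{align}

Finally, let
\[
N_0(a,b)=(\nabla b)a-a\dive b=a^1\nabla^\perp b^2-a^2\nabla^\perp b^1,
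\qquad N=QN_0 .
\]
Then $\dive N_0(a,b)=\tr(\nabla a\nabla b)-\dive a\dive b$, and
\begin{equation}\label{leibniz}
\LL^*N_0(a,b)=N_0(Da,b)+N_0(a,Db).
\end{equation}
Also $N_0(a,b)-N_0(b,a)=\nabla^\perp(a\times b)$, and $a\times b$ vanishes on
$\partial\Om$ if $a$ and $b$ are tangent. For such fields we therefore have,
using \eqref{divcurl},
\begin{equation}\label{null}
N(a,b)=N(b,a),\qquad
\|N(a,b)\|_{W^{1,p}}\le C_p\|a\|_{W^{1,2p}}\|b\|_{W^{1,2p}} .
\end{equation}

\section{The Initial Data, Main Theorems, and discussion}

\subsection{Main results}
We write $\|\cdot\|_p$ for the norm of $L^p(\Om)$. For $H^3$ data satisfying
\eqref{compat}, $T(k)$ denotes the maximal time of existence of the $H^3$
solution (see the appendix).

\begin{defi}
Let $M\ge1$. A pair $(\rho,u)$ is \emph{$M$-prepared} if it belongs to $H^3$,
satisfies \eqref{compat}, and
\begin{equation}\label{prepared}
\|u\|_2+\|\om\|_\infty+k\|f\|_{W^{2,4}}+\sqrt k\,\|\si\|_{W^{1,4}}
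+\|D^2f\|_{H^1}+\frac1{\sqrt k}\|D^2u\|_{H^1}\le M .
\end{equation}
\end{defi}

By \eqref{second}, a bound on
$\|u\|_{H^3}+\sqrt k\|\si\|_{H^2}+k\|f\|_{H^3}$ implies \eqref{prepared}. In
particular, the planar data of \cite[Theorem 3.1]{DE} with $s=3$ are prepared.
However, \eqref{prepared} does not bound any derivative of $\om$.

\begin{theorem}\label{first}
For each $M$ there are positive constants $k_0,c_0,M'$, depending only on
$\Om,\Pi,M$, with the following property. If $k\ge k_0$ and the initial data are
$M$-prepared, then $T(k)>c_0\sqrt k$, and the solution is $M'$-prepared for
$0\le t\le c_0\sqrt k$.

On the torus $\mathbb R^2/(2\pi\mathbb Z)^2$, if $\Pi''(1)\ne-2$, there are
$M$-prepared data, with $M$ independent of $k$, for which $T(k)=O(\sqrt k)$.
\end{theorem}

In section \ref{balanced} we associate to a solenoidal field $v$ a
\emph{balanced state} $(\rho^b[v],u^b[v])$, with $Pu^b[v]=v$. It depends only on
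$\Om,\Pi,k$ and $v$. The \emph{imbalance} of a pair $(\rho,u)$ is
\[
\cI=\sqrt k\,\big\|\rho-\rho^b[Pu]\big\|_2+\big\|u-u^b[Pu]\big\|_2 .
\]

\begin{theorem}\label{main}
Assume that $\partial\Om$ and $\Pi$ are real analytic. For each $M$ there are
positive constants $k_0,c_0,M'$, depending only on $\Om,\Pi,M$, such that the
following holds for $k\ge k_0$.

1) If $v\in H^3$ is solenoidal and $\|v\|_2+\|\curl v\|_\infty\le4M$, then the
balanced state of $v$ is defined and is $M'$-prepared.

2) Let the initial data be $M$-prepared, and let
\[
\cI(0)\le k^{-1/2}e^{-L},\qquad\text{where}\quad 1\le L\le k^{1/24}.
\]
Then $T(k)>c_0L\sqrt k$, and
\[
\cI(t)\le M'k^{-1/2}e^{-L/2}\qquad\text{for}\quad 0\le t\le c_0L\sqrt k .
\]
\end{theorem}

\begin{coro}\label{cor}
Under the same assumptions, let $v_0\in H^3$ be solenoidal with
$\|v_0\|_2+\|\curl v_0\|_\infty\le M$. There are positive constants $k_0,c_0,C$,
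depending only on $\Om,\Pi,M$, such that for $k\ge k_0$ the motion issuing from
the balanced state of $v_0$ exists for $0\le t\le c_0k^{13/24}$. On this interval
\[
\cI(t)\le\exp\big(-\tfrac12k^{1/24}\big),\qquad
\|Du-Q(v\cdot\nabla v)\|_\infty\le Ck^{-1/2}.
\]
\end{coro}

The last inequality says that the acceleration is close to the one given by the
incompressible pressure of $v(t)$. An example in \cite[\S1]{DE} shows that this
can fail for data that are only prepared.

\subsection{Discussion and brief review of the literature}
The incompressible limit on a fixed time interval goes back to
\cite{E1,E2,KM,Sc}. Secchi \cite{Se} studied large times in the half-plane. In the
whole plane, for general data with vorticity of size one, the lower bound in the
literature is $T(k)\ge c\log\log k$; see \cite{HS} and the related work
\cite{DH}. Alinhac \cite{A} obtained the order $\sqrt k$ for axisymmetric data.
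For Chaplygin gases, Hou and Yin \cite{HY} reach the reciprocal of the size of the
vorticity, which is a time of order one in our units. These works use the
dispersion of sound, which is absent here. The low regularity local theory of
Zhang \cite{Z} requires the gradient of the specific vorticity to be in $L^8$.

Preparing data by making many time derivatives bounded is Kreiss's idea
\cite{Kr}. The existence and accuracy of slow manifolds is a long-standing
question for the shallow water equations and related models; see \cite{Lo,V}.
Exponential accuracy by optimal truncation is classical in finite dimensions
\cite{Ne}, in particular for strong constraining forces \cite{BGG}. Temam and
Wirosoetisno \cite{TW} proved it for the viscous primitive equations, using
Gevrey regularity in space. An inviscid fluid has no uniform regularity of that
kind on our time intervals, and we know of no earlier result like Theorem
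\ref{main} for such a fluid.

We borrow several ideas. The use of material derivatives of $f$ comes from
\cite{E2,DE}. The Taylor recursion for particle paths is that of Zheligovsky and
Frisch \cite{ZF} in the incompressible case. Its estimation in $L^p$ spaces whose
exponents decrease with the order follows the work of Gamblin \cite{G} and Sueur
\cite{Su} on flows with bounded vorticity. The multiplier of Lemma \ref{gauge} is
modeled on the Coulomb gauge \cite{U}.

We have not optimized the exponent $1/24$. We do not know whether balanced
motions last for an exponentially long time, and we prove that the time in
Theorem \ref{first} is sharp only on the torus.

\section{Estimates for $D^2f$ and $D^2u$}\label{estimates}

Let $\ep=k^{-1/2}$, and replace $u$ by $\ep u$ and $t$ by $t/\ep$. From now on
\eqref{euler} and \eqref{second} hold with $k=1$. For $M$-prepared data
\begin{gather*}
\|u\|_2+\|\om\|_\infty\le M\ep,\\
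\|f\|_{W^{2,4}}+\|\si\|_{W^{1,4}}+\|D^2f\|_{H^1}+\|D^2u\|_{H^1}\le M\ep^2 ,
\end{gather*}
and the time $\sqrt k$ has become $\ep^{-2}$. Consider an $H^3$ solution on
$[0,T]$ with such data. For an exponent $4\le p_*<\infty$, define the continuous
functions of time
\begin{align*}
\cM&=\|f\|_{W^{2,4}}+\|\si\|_{W^{1,4}}+\|D^2f\|_{p_*}+\|D^2u\|_{p_*},\\
\La&=1+\ep^{-2}\big(\|D^2f\|_{H^1}+\|D^2u\|_{H^1}\big).
\end{align*}

\begin{assump}\label{boot}
$\cM\le K\ep^2$ on $[0,T]$.
\end{assump}

Constants $C_*$ depend only on $\Om,\Pi,M$ and on Lebesgue exponents. Constants
$C$, and those implied by $O(\cdot)$, may depend on $K$ as well. We take $\ep$
small in terms of the same quantities. Nothing depends on $T$ or on the $H^3$
norm. A bound ``in every $L^p$'' means that for each $p<\infty$ the bound holds
once $p_*$ is large enough. Only finitely many exponents are used in the end, so
$p_*$ can be fixed as an absolute constant.

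\begin{prop}\label{top}
Under Assumption \ref{boot},
\begin{gather}
\La(t)\le C_*e^{C\ep^2t},\label{growth}\\
\cM\le C_*\big(\|D^2f\|_{p_*}+\|D^2u\|_{p_*}+\ep^2\big).\label{recover}
\end{gather}
\end{prop}

The rest of this section proves the proposition.

\subsection{Elliptic bounds}
Conservation of energy and mass, and the transport of $\om/\rho$, give
\begin{equation}\label{cons}
\|u\|_2+\|\om\|_\infty\le4M\ep,\qquad \Big|\int(\rho-1)\Big|\le C_*\ep^2 .
\end{equation}
By \eqref{divcurl}, $\|u\|_{W^{1,p}}\le C_*\ep$ and $\|z\|_{W^{2,4}}\le C\ep^2$.
The function $h$ solves $\Delta h=D^2f-\tr A^2$ with $\partial_\nu h=-S(u,u)$.
Hence
\[
\|\nabla h\|_{W^{1,p}}\le C_*(\|D^2f\|_p+\ep^2).
\]
Together with $\nabla(c^2\si)=D^2u-A^T\nabla h$, $\int\si=0$ and \eqref{cons},
this proves \eqref{recover}. It also shows that $DA=-\nabla^2h-A^2$ and
$\nabla\si$ are $O(\ep^2)$ in every $L^p$.

Commuting $D$ with $\nabla$, we find that in $L^2$
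\begin{equation}\label{third}
D^3u=-c^2\nabla D^2f+O(\ep^3),\qquad D^3h=-c^2\dive D^2u+O(\ep^3).
\end{equation}
Moreover $\int D^2f=\int\si^2$. By \eqref{second} and \eqref{compat},
$\curl D^2u$ and $PD^2u$ are $O(\ep^3)$ in $L^2$, and $D^2u\cdot\nu$ is the trace
of a function that is $O(\ep^3)$ in $H^1$. So \eqref{divcurl} gives
\begin{equation}\label{equiv}
C_*^{-1}\ep^2\La\le\ep^2+\|D^3h\|_2+\|D^3u\|_2\le C_*\ep^2\La .
\end{equation}

\subsection{Three classes of functions}
For an integer $m\ge0$ we write:
\begin{itemize}
\item $g\in\cF_m$ if $g,Dg$ are $O(\ep^m)$ in every $L^p$, and $D^2g$ is
$O(\ep^m\La)$ in $L^2$;
\item $g\in\cS_m$ if $g,Dg$ are $O(\ep^m)$ and $D^2g$ is $O(\ep^m\La)$, all in
every $L^p$;
\item $g\in\cG_m$ if $g,Dg,D^2g$ are $O(\ep^m)$ in every $L^p$, and $D^3g$ is
$O(\ep^m\La)$ in every $L^q$ with $q<2$.
\end{itemize}
The index $m+$ means that the bounds on the derivatives hold with $\ep^{m+1}$ in
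place of $\ep^m$. A superscript $b$ adds the bound $\|g\|_\infty=O(\ep^m)$. Thus
$\cG\subset\cS\subset\cF$, and $\cF_{m+1}\subset\cF_{m+}\subset\cF_m$, and
similarly for $\cS$ and $\cG$. By H\"older's inequality,
\begin{equation}\label{products}
\cG\cdot\cG\subset\cG,\qquad\cS\cdot\cS\subset\cS,\qquad
\cS^b\cdot\cF\subset\cF,\qquad\cF^b\cdot\cF^b\subset\cF^b .
\end{equation}
In these products the indices add, and the sign $+$ is kept if both factors have
it. Only the highest derivative carries $\La$, so all bounds are linear in $\La$.

The preceding estimates, with $D\om=-\si\om$ and
$D^2A=\nabla D^2u-(\nabla Du)A-D(A^2)$, give
\[
u,\om\in\cG^b_{1+},\qquad f,\,h,\,c-1\in\cG_2^b,\qquad
\si,\nabla f,\nabla h,\nabla c\in\cF_2^b,\qquad A\in\cF_{1+}.
\]
Smooth functions of $x$ belong to $\cG^b_{0+}$.

\begin{lemma}\label{calculus}
a) $P$ and $Q$ preserve each of the classes, apart from the superscript $b$.

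b) If $y$ is solenoidal and $y,\curl y\in\cG_m$, then $\nabla y\in\cG_m$. The same
holds with $m+$.

c) Suppose $\nabla g\in\cG_m$, and either $g\in\cG_m$ or $\int g=0$. Then
$D^jg=O(\ep^m)$ in every $W^{1,p}$ for $j\le2$, and $D^3g=O(\ep^m\La)$ in every
$W^{1,q}$, $q<2$. In particular $g\in\cG^b_m$ and $Dg\in\cS_m^b$.
\end{lemma}

\begin{proof}
For a), apply \eqref{comm} repeatedly. Each commutator brings a factor $A$, $DA$
or $D^2A$. The last occurs only in a third derivative, where it multiplies a
function bounded in every $L^p$.

For b), let $X$ be a smooth tangent field and $g=\curl y$. Then
$(\nabla y)X=\nabla(X\cdot y)-(\nabla X)^Ty+gX^\perp$. By \eqref{null},
\[
(\nabla y)X=P\big(gX^\perp-(\nabla X)^Ty\big)+Q\big((\nabla X)y-y\dive X\big).
\]
Since $\nabla y$ has trace zero, $(\nabla y)X^\perp=-((\nabla y)X)^\perp-gX$. Now
use a) and finitely many fields $X$ with no common zero.

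For c), use $\nabla D^jg=\LL^j\nabla g$ and the Poincar\'e and Sobolev
inequalities. If $\int g=0$, the mean of $D^jg$ is controlled through
$\int(D+\si)^jg=0$.
\end{proof}

The lemma gives $v\in\cG^b_{1+}$ and $\nabla v\in\cG_{1+}$. The identity
$Dv=(\nabla v)u-P(\om u^\perp)$ shows that $Dv\in\cS_{2+}$. This field is bounded
because $\nabla Dv=D\nabla v+(\nabla v)A$. Since $z=u-v$ and
$\|z\|_{W^{2,4}}\le C\ep^2$, we conclude that
\[
Dv\in\cS^b_{2+},\qquad z\in\cG_2^b,\qquad H,\,Dz\in\cF_2^b .
\]

\subsection{The multiplier}
We have no uniform $L^\infty$ bound for $\nabla v$. The next lemma constructs a
vector field $\al D-\be\cdot\nabla$, close to $\partial_t$, whose derivatives will
cancel $\nabla v$ in the energy identity.

\begin{lemma}\label{gauge}
There are a function $\al$ and a solenoidal field $\be$ such that
\begin{gather*}
\al-1\in\cG_2^b,\qquad\nabla\al\in\cG_2,\qquad D\al\in\cS_2^b,\\
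\be-v\in\cG_3^b,\qquad\nabla(\be-v)\in\cG_3,\qquad D(\be-v)\in\cS_3^b,\\
\pi_0:=c^2\nabla\al-(\nabla v)^T\be\in\cG_2^b,\qquad
\pi_1:=\nabla\be-\al\nabla v\in\cG_3^b .
\end{gather*}
\end{lemma}

\begin{proof}
Let $\Theta y$ be the function with mean zero and gradient $Qy$. We solve
\[
a=\Theta\big(c^{-2}(\nabla v)^T(v+P\hat\be)\big),\qquad
\hat\be^i=\Theta(a\nabla v^i),
\]
in the Banach space with norm
$\sup_t\big(\sum_{j\le2}\|D^ja\|_\infty+\La^{-1}\|D^3a\|_2\big)$. Its unit ball
lies in $\cG_0$. By Lemma \ref{calculus}, the right side of the first equation is
an affine function of $a$ whose constant and linear parts both have norm
$O(\ep^2)$. So there is a solution $a$ of norm $O(\ep^2)$. Put $\al=1+a$ and
$\be=v+P\hat\be$. Lemma \ref{calculus} gives every assertion except the
$L^\infty$ bounds on $\pi_0$ and $\pi_1$.

The field $c^{-2}\pi_0=-P(c^{-2}\be^i\nabla v^i)$ is solenoidal. Its curl is
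$-\nabla(c^{-2}\be^i)\times\nabla v^i$, which is $O(\ep^2)$ in $L^4$. So the field
is $O(\ep^2)$ in $W^{1,4}\subset L^\infty$. In the same way, the matrix
$\hat\pi=\nabla\hat\be-a\nabla v$, whose rows are $-P(a\nabla v^i)$, is
$O(\ep^3)$ in $W^{1,4}$.

Now $\pi_1=\hat\pi-\nabla^2\psi$, where $\Delta\psi=\tr\hat\pi$ and
$\partial_\nu\psi=\hat\be\cdot\nu$. For a smooth tangent field $X$ we have on
$\partial\Om$
\[
X\cdot\nabla(\hat\be\cdot\nu)=\nu\cdot\hat\pi X+aS(X,v)-S(X,\hat\be),
\]
and the right side is $O(\ep^3)$ in $W^{1,4}(\Om)$. Regularity for the Neumann
problem gives $\nabla\psi=O(\ep^3)$ in $W^{2,4}$, which bounds $\pi_1$.
\end{proof}

It follows that the two quantities
\begin{equation}\label{B}
B_0=c^2\nabla\al-A\be=\pi_0-\om\be^\perp-H\be,\qquad
B_1=\nabla\be-\al A=\pi_1-\al H
\end{equation}
belong to $\cF_2^b$.

\subsection{A linear system}
Let $Jy=Q(\om y^\perp)$. On gradients, $J$ is skew-symmetric. For $Y=(r,w)$ with
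$w=Qw$, consider
\begin{equation}\label{linear}
Dr+c^2\dive w=F_1,\qquad\LL w+\nabla r+Jw=F_2,\qquad
w\cdot\nu=0\ \text{ on }\partial\Om .
\end{equation}
Solutions and sources belong to $L^\infty_tL^2_x$. The boundary condition is
understood weakly: the first equation is tested against functions that are smooth
up to $\partial\Om$. Define
\begin{gather*}
\tilde r=\al r+\be\cdot w,\qquad y=\al w+c^{-2}r\be,\qquad\tilde w=Qy,\\
E(Y)=\int\big(c^{-2}r\tilde r+w\cdot\tilde w\big),\qquad
Y^+=(D\tilde r,\,Q\LL^*\tilde w).
\end{gather*}
For small $\ep$ we have $\frac12\|Y\|_2^2\le E(Y)\le2\|Y\|_2^2$.

\begin{lemma}\label{lin}
a) Every solution of \eqref{linear} satisfies
\[
\Big|\frac d{dt}E(Y)\Big|\le C\big(\|F\|_2+\ep^2\|Y\|_2\big)\|Y\|_2 .
\]

b) If $Y\in\cF_2^b$ and $F\in\cF_{3+}$, then $Y^{++}$ solves \eqref{linear} with a
source that is $O(\ep^4\La)$ in $L^2$. Moreover $Y^{++}=D^2Y+O(\ep^3\La)$ in
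$L^2$.
\end{lemma}

\begin{proof}
Suppose first that $DY\in L^\infty_tL_x^2$. Then $Y\in L^\infty_tH_x^1$ and $w$ is
tangent. We substitute $Dr$ and $Dw=F_2-\nabla r-Jw-A^Tw$ from \eqref{linear}. We
also use $\dive\be=0$, $Q\LL^*\tilde w=Q\LL^*y$, and
\[
Q\big(\nabla(\be\cdot w)-\be\dive w\big)=Q\big((\nabla\be)^Tw+(\nabla\be)w\big),
\]
which follows from \eqref{null} and the symmetry of $\nabla w$. The result is
\begin{equation}\label{dual}
D\tilde r+c^2\dive\tilde w=G_1,\qquad
Q\LL^*\tilde w+\nabla\tilde r+J\tilde w=G_2,
\end{equation}
where
\begin{align*}
G_1&=\al F_1+\be\cdot F_2+B_0\cdot w-\be\cdot Jw+rD\al+w\cdot D\be
+c^2r\,\be\cdot\nabla c^{-2},\\
G_2&=Q\big(\al F_2+c^{-2}F_1\be+c^{-2}rB_0+(B_1+B_1^T)w+wD\al+rD(c^{-2}\be)\big)\\
&\qquad+Q\big(\si y-(\al-1)Jw\big)+JQ(y-w).
\end{align*}
The unbounded matrix $A$ appears only through \eqref{B}. Hence
$\|G\|_2\le C(\|F\|_2+\ep^2\|Y\|_2)$. From \eqref{linear} and \eqref{dual},
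\[
\frac d{dt}E(Y)=\int\Big(c^{-2}(F_1\tilde r+rG_1)+F_2\cdot\tilde w+w\cdot G_2
+r\tilde r(D+\si)c^{-2}\Big),
\]
because the divergence terms and the terms containing $J$ cancel. This proves a)
when $DY\in L_t^\infty L_x^2$. The general case follows by the regularization
given in the appendix.

Next we apply $D$ and $\LL$ to the two equations \eqref{dual}. For smooth $\psi$,
\[
\int\LL^*\tilde w\cdot\nabla\psi
=-\frac d{dt}\int\psi\dive\tilde w+\int D\psi\,\dive\tilde w .
\]
That is, $\dive Q\LL^*\tilde w=(D+\si)\dive\tilde w$, with the weak boundary
condition. Using \eqref{LQ} to commute $J$, we find that $Y^+$ solves
\eqref{linear} with source
\begin{align*}
F_1^+&=DG_1+(\si-D\log c^2)(G_1-D\tilde r),\\
F_2^+&=\LL G_2+JP(\Sigma\tilde w)+J(\si\tilde w)
+Q\big(\Sigma P(\om\tilde w^\perp)\big).
\end{align*}
Furthermore,
\[
Y^+-DY=\big(D(\tilde r-r),\ Q\LL^*(\tilde w-w)+A^Tw-Q(\Sigma w)\big).
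\]

To prove b), write $g\in\cF'_m$ if $g=O(\ep^m)$ in every $L^p$ and
$Dg=O(\ep^m\La)$ in $L^2$. These classes are preserved by $P$ and $Q$. We have
\[
\cF_l^b\cdot\cF_m'\subset\cF'_{l+m},\qquad A\cdot\cF_m\subset\cF'_{m+1},\qquad
D\cF_m\subset\cF_m',\qquad D\cF_{m+}\subset\cF'_{m+1}.
\]
Under the hypotheses of b), \eqref{products} gives $G\in\cF_{3+}$. Hence
$F^+\in\cF_4'$, $Y^+\in\cF_2'$ and $Y^+-DY\in\cF_3'$. We may therefore repeat the
computation for $Y^+$. The new $G$ belongs to $\cF'_4$. Consequently
$F^{++}=O(\ep^4\La)$ and $Y^{++}-DY^+=O(\ep^3\La)$ in $L^2$.
\end{proof}

\subsection{Reduction of the Euler equations to the linear system}

\begin{lemma}\label{entry}
There is a solution $Y\in\cF_2^b$ of \eqref{linear} with $F\in\cF_{3+}$ and
$Y-(Dh,Du)\in\cF_{2+}$.
\end{lemma}

\begin{proof}
We write $\equiv$ for equality modulo $\cF_{3+}$, and use \eqref{products} and
Lemma \ref{calculus} throughout. Recall that $Du=-\nabla h$.

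\emph{Step 1.} Let $b=v$ or $b=\be$. Let $a$ be tangent, with $a\in\cS^b_{1+}$ and
$\nabla a\in\cF_{1+}$. We claim that
\begin{equation}\label{LN}
\LL N(a,b)\equiv Q\big((\nabla b)Da\big).
\end{equation}
The field $\dot b=Db-S(u,b)\nu$ is tangent and belongs to $\cS^b_{2+}$. By
\eqref{LQ}, \eqref{leibniz} and \eqref{null},
\[
\LL N(a,b)=N(Da,b)+N(\dot b,a)+N(a,S(u,b)\nu)+Q(\Sigma N(a,b)).
\]
The second and third terms are $\equiv0$. So is the fourth, because
$N(a,b)=Q((\nabla b)a)$ belongs to $\cS_{2+}$ and is bounded by \eqref{null}. This
proves \eqref{LN}.

\emph{Step 2.} We claim that
\begin{equation}\label{DDv}
D^2v+(\nabla v)\nabla h\in\cF_3 .
\end{equation}
We have $QDv=N(u,v)$, and \eqref{LN} gives $DN(u,v)\equiv-Q((\nabla v)\nabla h)$.
The remaining part of $Dv$ is $y=PDv=-PDz=P(z^i\nabla u^i)$, which lies in
$\cS^b_{2+}$. Since $QDy=Q((A-\si)y)\equiv0$ and $A^Ty\equiv0$,
\begin{align*}
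Dy\equiv P\LL y&=P\big(Dz^i\nabla u^i+z^i\nabla Du^i\big)
=P\big(A^TDz-HDu\big)\\
&\equiv-P\big((\nabla v)^T\nabla h\big).
\end{align*}
Therefore $D^2v+(\nabla v)\nabla h\equiv P(\om(\nabla h)^\perp)\in\cF_3$.

\emph{Step 3.} Put $\chi=\al\nabla h+H\be$, and define
\[
r=\al Dh+\be\cdot Dz,\qquad w=-Q\chi-N(u,\be)-N(f\be,v)+Q(\lambda\nu).
\]
Here $\lambda$ is chosen to make $w$ tangent. With $\gamma=\be-\al v\in\cG_3^b$,
it is
\begin{align*}
\lambda&=-\al S(u,u)+S(\be,z)+S(u,\be)+fS(\be,v)\\
&=S(u+z,\gamma)-\al S(z,z)+fS(\be,v).
\end{align*}
The second expression shows that $\lambda\in\cG_4^b$ and
$\nabla\lambda,D\lambda\in\cF_4$. In particular $P(\lambda\nu)\in\cG_4^b$. Thus
$\dive(\lambda\nu)\equiv0$, and $\LL Q(\lambda\nu)\equiv0$ by \eqref{LQ}. It is
also clear that $r\in\cF_2^b$, $r-Dh\in\cF_3$ and $w+\nabla h\in\cF_{2+}$.

\emph{Step 4.} By \eqref{second},
\begin{align*}
Dr&\equiv\al c^2(\Delta h+\tr A^2)+c^2\be\cdot\nabla\si+\nabla h\cdot A\be
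-\be\cdot D^2v,\\
-\dive w&\equiv\al\Delta h+\nabla\al\cdot\nabla h+\be\cdot\nabla\si
+\tr\big((A+H)\nabla\be\big)+\nabla f\cdot(\nabla v)\be .
\end{align*}
Since $\nabla\be=\al(A-H)+\pi_1$, it follows that
\begin{align*}
Dr+c^2\dive w&\equiv c^2\big(\al\tr H^2-\tr((A+H)\pi_1)\big)-B_0\cdot\nabla h\\
&\qquad-\om\be^\perp\cdot\nabla h-\be\cdot\big(D^2v+(\nabla v)\nabla h\big).
\end{align*}
Each term belongs to $\cF_4$, the last by \eqref{DDv}. This is the first equation
of \eqref{linear}. It shows that $\dive w=O(\ep^2)$ in $L^4$, so
$w=O(\ep^2)$ in $L^\infty$.

\emph{Step 5.} We have $\chi=\al\nabla h+\be^i\nabla z^i$, so
$P\chi=-P(h\nabla\al+z^i\nabla\be^i)\in\cG_3$. This field is bounded, since
$\curl\chi=O(\ep^3)$ in $L^4$. By \eqref{LQ},
\begin{align*}
\LL Q\chi\equiv Q\LL\chi&\equiv Q\big(\al\nabla Dh+\be^i\nabla Dz^i\big)\\
&\equiv\nabla r+Q\big(c^2\si\nabla\al+(\nabla\be)^T\nabla h\big).
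\end{align*}
By \eqref{LN},
\[
\LL N(u,\be)\equiv-Q\big((\nabla\be)\nabla h\big),\qquad
\LL N(f\be,v)\equiv-Q\big(\si(\nabla v)\be\big).
\]
Now $c^2\nabla\al-(\nabla v)\be=B_0+H\be\in\cF_2^b$, and
$\curl\be-\om\in\cG_3^b$. Adding the three formulas gives
\[
-\LL w\equiv\nabla r-Q\big(\om(\nabla h)^\perp\big)\equiv\nabla r+Jw ,
\]
which is the second equation of \eqref{linear}.
\end{proof}

We can now prove \eqref{growth}. Let $Y$ be as in Lemma \ref{entry}. By Lemma
\ref{lin}b), $Y^{++}=(D^3h,D^3u)+O(\ep^3\La)$ in $L^2$. By \eqref{equiv}, the
quantity $\mathcal E=\ep^4+E(Y^{++})$ is comparable to $\ep^4\La^2$, with
constants $C_*$. Lemma \ref{lin} then gives
\[
\frac{d\mathcal E}{dt}\le C\ep^6\La^2\le C\ep^2\mathcal E .
\]
Since $\La$ is continuous and $\La(0)\le1+M$, Proposition \ref{top} follows.

\section{The Balanced State}\label{balanced}

In this section $\partial\Om$ and $\Pi$ are analytic. We write $\rho=\varrho(h)$
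and regard $c$ as a function of $h$. Then $\varrho$ is analytic near $0$,
$\varrho(0)=1$, and $\varrho'/\varrho=c^{-2}$. Set
\[
n=\lfloor\ep^{-1/12}\rfloor,\qquad R=\frac1{\ep n^3}.
\]
Thus $n$ is large, and $n^2R^{-3}\le\ep^2$.

\subsection{Construction}
We seek Taylor polynomials, in an auxiliary time $\tau$, for the particle paths
and the enthalpy:
\[
\eta=x+\xi,\qquad\xi=\sum_{j=1}^n\xi_j(x)\tau^j,\qquad
\hh=\sum_{j=0}^n\hh_j(x)\tau^j .
\]
Products and compositions are expanded in $\tau$ and truncated after degree $n$.
A prime denotes $\partial_\tau$, and $[\,\cdot\,]_j$ denotes the coefficient of
$\tau^j$. Put $\Phi=\nabla\eta$ and $\Gamma=\varrho(\hh_0)/\varrho(\hh)$. Given a
solenoidal field $v$, we impose
\begin{gather}
P\xi_1=v,\qquad P[\Phi^T\eta']_j=0\quad(1\le j\le n-1),\label{b1}\\
\nabla\hh_j=-Q[\Phi^T\eta'']_j\quad(j\le n-2),\qquad
\nabla\hh_{n-1}=\nabla\hh_n=0,\label{b2}\\
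\det\Phi=\Gamma,\qquad\int\varrho(\hh_0)=|\Om|,\qquad
d(\eta)=0\ \text{ on }\partial\Om .\label{b3}
\end{gather}
Since $(\Phi^T\eta')'=\Phi^T\eta''+\frac12\nabla|\eta'|^2$, \eqref{b1} shows that
$Q$ can be dropped in \eqref{b2}. So these are the equations of motion in Lagrange
coordinates, closed by the second condition in \eqref{b2}. The \emph{balanced
state} is
\[
\rho^b[v]=\varrho(\hh_0),\qquad u^b[v]=\xi_1 .
\]
We use the norms
\[
\|\xi\|_R=\sum_{j=1}^nR^j\|\xi_j\|_{W^{1,4n/j}},\qquad
\|\hh\|_R=\sum_{j=0}^nR^j\|\hh_j\|_{W^{1,4}} .
\]
Both are algebra norms, up to a constant independent of $n$. By H\"older's
inequality, $\nabla\xi_a\nabla\xi_b$ lies in $L^{4n/(a+b)}$.

Let $\Phi^\#=(\tr\Phi)I-\Phi$ be the adjugate matrix. We shall use the following
fact twice. If $d(\eta)=0$ and $\nabla d(\eta)\cdot W=0$ on $\partial\Om$, up to
some degree in $\tau$, then up to that degree
\begin{equation}\label{piola}
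\nu\cdot\Phi^\#W=0\quad\text{on }\partial\Om .
\end{equation}
Indeed, for tangent $X$, both $W$ and $\Phi X$ are orthogonal to $\nabla d(\eta)$,
whose constant term is a unit vector. So $W\times\Phi X=0$, which is
\eqref{piola}.

\begin{lemma}\label{exist}
Let $v\in H^3$ be solenoidal, with $\|v\|_2+\|\curl v\|_\infty\le4M\ep$. Then
\eqref{b1}--\eqref{b3} has a unique solution with
$\|\xi\|_R+\|\hh\|_R\le n^{-3/2}$. It is a $C^1$ function of $v\in W^{1,4n}$, and
$\xi_j,\hh_j\in W^{2,4}$. Moreover,
\begin{gather}
\|\xi\|_R\le C_*n^{-2},\qquad\|\hh\|_R+\|\Gamma-1\|_R\le C_*R^{-2},\label{size}\\
\|\xi_1\|_{W^{1,p}}\le C_*\ep,\qquad
\|\xi_2\|_{W^{1,p}}+\|\hh_0\|_{W^{2,p}}+\|Q\xi_1\|_{W^{2,4}}\le C_*\ep^2
\label{low}
\end{gather}
for each fixed $p<\infty$.
\end{lemma}

\begin{proof}
Given $(\xi,\hh)$, define $(\bar\xi,\bar\hh)$ as follows. The gradient of
$\bar\hh_j$ is the right side of \eqref{b2}, and
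$\int\bar\hh_0=\int(\hh_0+1-\varrho(\hh_0))$. Next, $P\bar\xi_1=v$ and
\[
P\bar\xi_j=-\sum_{a+b=j}\frac bj\,P\big((\nabla\xi_a)^T\xi_b\big)\qquad(j\ge2).
\]
Finally, for $j\ge1$,
\[
\dive\bar\xi_j+\bar\hh_j=[\Gamma+\hh-\det\nabla\xi]_j,\qquad
\bar\xi_j\cdot\nu=[\xi\cdot\nu-d(x+\xi)]_j\ \text{ on }\partial\Om .
\]
The divergence theorem determines the mean of $\bar\hh_j$, and then $\bar\xi_j$ is
determined. The fixed points of this map are the solutions of
\eqref{b1}--\eqref{b3}.

The right sides in the last display vanish to second order in $(\xi,\hh)$. By
analyticity they are convergent power series in our algebras; the boundary term is
extended to $\Om$ with a fixed cutoff. The curl of $(\nabla\xi_a)^T\xi_b$ is
$\nabla\xi_b^i\times\nabla\xi_a^i$. The constant in \eqref{divcurl} is at most
$C_*n$ for $4\le p\le4n$, and $\partial_\tau^2$ costs a factor $n^2R^{-2}$. With
$\mu=\|\xi\|_R+\|\hh\|_R\le n^{-3/2}$, we obtain
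\[
\|\bar\xi\|_R+\|\bar\hh\|_R\le C_*n\big(R\ep+\mu^2+n^2R^{-2}\mu\big)
\le C_*n^{-2}.
\]
The same estimates bound the derivative of the map by
$C_*n(\mu+n^2R^{-2})\le\frac12$. So the map is a contraction. It is smooth in all
its arguments, which gives the $C^1$ dependence on $v$. Since $v\in W^{2,4}$,
induction on $j$ and elliptic regularity give $\xi_j\in W^{2,4}$. Then
$\hh_j\in W^{2,4}$ by \eqref{b2}.

By \eqref{b2}, $\sum R^j\|\nabla\hh_j\|_4\le C_*n^2R^{-2}\|\xi\|_R\le C_*R^{-2}$.
Since $(\det\Phi)'=\dive(\Phi^\#\eta')$, \eqref{piola} gives $\int\Gamma_j=0$ for
$j\ge1$. Together with $\int\varrho(\hh_0)=|\Om|$, this yields
$\sum R^j|\int\hh_j|\le C_*\|\hh\|_R^2$. So \eqref{size} holds.

At the lowest orders our equations read
\begin{equation}\label{loworder}
\begin{gathered}
\dive\xi_1=\Gamma_1=-c^{-2}(\hh_0)\hh_1,\qquad\xi_1\cdot\nu=0,\\
2\xi_2=-\nabla\hh_0,\qquad\dive\xi_2=\Gamma_2-\det\nabla\xi_1,\qquad
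2\xi_2\cdot\nu=S(\xi_1,\xi_1),\\
\nabla\hh_1=-6\xi_3-2(\nabla\xi_1)^T\xi_2 .
\end{gathered}
\end{equation}
By \eqref{size}, $\Gamma_1$ and $\Gamma_2$ are at most $C_*R^{-3}\le C_*\ep^2$ in
$W^{1,4}$. So \eqref{divcurl}, with a fixed exponent, gives \eqref{low}.
\end{proof}

\subsection{Evolution of the imbalance}
Consider again a solution satisfying Assumption \ref{boot}. By \eqref{cons},
Lemma \ref{exist} applies to $v(t)$ for each $t$. The resulting $\xi_j$ and
$\hh_j$ are $C^1$ in $t$ with values in $W^{1,4}$, so $D\xi_j$ and $D\hh_j$ belong
to $W^{1,4}$. Put
\[
Y=(r,w)=(h-\hh_0,\ u-\xi_1),\qquad\delta=\ep^{-2}8^{-n}.
\]
The field $w$ is a tangent gradient, and $\|Y\|_{W^{2,4}}\le C\ep^2$.

\begin{prop}\label{imb}
$Y$ solves \eqref{linear} with $\|F\|_2\le C\ep^2(\|Y\|_2+\delta)$. Consequently
\begin{equation}\label{lowgrowth}
\|Y(t)\|_2\le C\big(\|Y(0)\|_2+\delta\big)e^{C\ep^2t}.
\end{equation}
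\end{prop}

\begin{proof}
We compare the true material derivative with $\partial_\tau$. Let
\[
W=D\eta-\eta',\qquad\kappa=D\hh-\hh',\qquad\hat W=\Phi^\#W-\Gamma W_0 ,
\]
where $D\eta=u+\sum(D\xi_j)\tau^j$. Then $W_0=w$.

\emph{Step 1: the linearized equations.} Consider the following linear system for
a pair $(W,\kappa)$:
\begin{gather}
PW_j=\sum_{a+b=j,\ a\ge1}\frac{a-b}j\,P\big((\nabla\xi_a)^TW_b\big)
\qquad(1\le j\le n),\label{l1}\\
\nabla[\kappa+\eta''\cdot W]_j=-[\Phi^TW''-(\nabla\eta'')^TW]_j
\qquad(j\le n-2),\label{l2}\\
\nabla\kappa_{n-1}=\nabla\kappa_n=0,\qquad
\int\varrho'(\hh_0)(\kappa_0-W_0\cdot\nabla\hh_0)=0,\label{l3}\\
\dive\hat W=g:=\Gamma\big(c^{-2}(\hh_0)\kappa_0-c^{-2}(\hh)\kappa\big)
-W_0\cdot\nabla\Gamma,\qquad\hat W\cdot\nu=0 .\label{l4}
\end{gather}
In \eqref{l3}, $\varrho'$ is the derivative of the function $\varrho$.

The pair $(D\eta,D\hh)$ solves this system exactly. To get \eqref{l1}, apply
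$P\LL$ to $\Phi^T\eta'=(\eta^i)'\nabla\eta^i$. The result is
$P(\Phi^TD\eta'-(\nabla\eta')^TD\eta)$. Its coefficients of degree $1$ to $n-1$
vanish by \eqref{b1}. Its constant term vanishes because $\xi_1-u$ and $\LL u$ are
gradients. To get \eqref{l2}, apply $\LL$ to \eqref{b2}. The integral condition in
\eqref{l3} is the time derivative of $\int\varrho(\hh_0)=|\Om|$. Equation
\eqref{l4} follows from $(D+\si)\det\Phi=\dive(\Phi^\#D\eta)$ and \eqref{piola}.

Differentiating \eqref{b1}--\eqref{b3} in $\tau$, and using \eqref{loworder}, we
see that $(\eta',\hh')$ solves the same system, except in the equations with index
$j\ge n-2$.

\emph{Step 2: a weighted estimate.} Let $R_0=R/8$ and
$1/q_j=\frac12+\frac j{4n}$, so that $\frac43\le q_j\le2$. Put
\[
|W|=\sum_{j=0}^nR_0^j\|W_j\|_{q_j},\qquad
|\kappa|=\sum_{j=0}^nR_0^j\|\kappa_j\|_{4/3},
\]
and measure $g$ like $\kappa$. We read \eqref{l1} as an equation in $L^{q_j}$. We
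read \eqref{l2} and \eqref{l3} as formulas, in $L^{4/3}$, for $\kappa_j$ modulo
constants, together with a condition on the mean of $\kappa_0$. We read \eqref{l4}
as the two statements $\int g_j=0$ and $Q\hat W_j=\nabla\Delta^{-1}g_j$, the
second in $L^{q_j}$. Here $\Delta^{-1}$ is the Neumann inverse, applied after
removing the mean.

In this form no spatial derivative falls on $W$ or $\kappa$. By \eqref{size},
every term of index $j$, evaluated at $(\eta',\hh')$, is at most $C_*R^{-j}$.
Hence our pair $(W,\kappa)$ solves the system up to errors which occur only for
$j\ge n-2$, and whose total weighted norm is at most $C_*8^{-n}$.

By \eqref{l2}, the parts of the $\kappa_j$ with mean zero have total norm at most
$C_*(n^2R_0^{-2}|W|+8^{-n})$. By \eqref{size}, $g$ differs from $\kappa_0-\kappa$
by at most $C_*R^{-2}(|\kappa|+\|w\|_2)$. The conditions $\int g_j=0$ and
\eqref{l3} therefore control the means, and we get
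\begin{equation}\label{kappa}
|\kappa|+|g|\le C_*\big(n^2R_0^{-2}|W|+8^{-n}\big).
\end{equation}
The operator $\nabla\Delta^{-1}$ maps $L^{4/3}$ to $L^2$, and $P,Q$ are bounded on
$L^q$ uniformly for $\frac43\le q\le2$. Multiplication by $\nabla\xi$ has norm at
most $C_*n^{-2}$ for $|\cdot|$. So \eqref{l1} and \eqref{l4} give
\[
|W|\le\|w\|_2+C_*\big(n^{-2}|W|+|g|+8^{-n}\big).
\]
With \eqref{kappa} this implies $|W|\le C_*(\|w\|_2+8^{-n})$. Since
$n^2R_0^{-3}\le C_*\ep^2$, we conclude that
\begin{equation}\label{QW}
\|Q\hat W_1\|_2+\|Q\hat W_2\|_2\le C_*\ep^2\big(\|w\|_2+\delta\big).
\end{equation}

\emph{Step 3: the lowest coefficients.} From \eqref{l1} and the definition of
$\hat W$,
\begin{align*}
W_1&=P\big((\nabla\xi_1)^Tw\big)+Q\big((\nabla\xi_1)w\big)+Q\hat W_1,\\
W_2&=P\big((\nabla\xi_2)^Tw\big)
-Q\big((\nabla\xi_1)^\#W_1+(\nabla\xi_2)^\#w-\Gamma_2w\big)+Q\hat W_2 .
\end{align*}
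We use \eqref{QW} and \eqref{low} with $p=8$, so that no power of $n$ is lost:
\[
\|W_1\|_{8/5}\le C_*\ep(\|w\|_2+\delta),\qquad
\|W_2\|_{4/3}\le C_*\ep^2(\|w\|_2+\delta).
\]
By \eqref{l2} and \eqref{l3}, the function $\kappa_0+2\xi_2\cdot w$ has gradient
$2(\nabla\xi_2)^Tw-2W_2$, and it has mean zero with respect to the weight
$\varrho'(\hh_0)$. Hence
\begin{equation}\label{kappa0}
\|\kappa_0\|_2\le C_*\ep^2\big(\|w\|_2+\delta\big).
\end{equation}

\emph{Step 4: the equations for $Y$.} We have $D\hh_0=\kappa_0+\hh_1$ and
$D\xi_1=W_1-\nabla\hh_0$. Subtracting these from $Dh=-c^2\si$ and $Du=-\nabla h$,
and using \eqref{loworder}, we get
\begin{align*}
Dr+c^2\dive w&=-\kappa_0-\big(c^2(h)-c^2(\hh_0)\big)\dive\xi_1,\\
\LL w+\nabla r&=A^Tw-W_1 .
\end{align*}
The left side of the second equation is a gradient, so we may apply $Q$. Since
$(A^T-\nabla\xi_1)w=-\om w^\perp+(\nabla w)w$, the formula for $W_1$ gives
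\[
\LL w+\nabla r+Jw=Q\big((\nabla w)w\big)-Q\hat W_1 .
\]
Both $\nabla w$ and $\dive\xi_1$ are $O(\ep^2)$ in $L^\infty$. The bound on $F$ now
follows from \eqref{QW} and \eqref{kappa0}, and Lemma \ref{lin}a) gives
\eqref{lowgrowth}.
\end{proof}

\section{Proofs of Main Theorems}\label{proofs}

We first check that the bounds of section \ref{estimates} allow the solution to
be continued.

\begin{lemma}\label{cont}
a) Suppose $f\in W^{2,4}$, $\si\in W^{1,4}$ and $\om\in H^2$, with $u\in L^2$.
Suppose that \eqref{compat} holds and that the right sides of \eqref{second} lie
in $H^1$. Then $(f,u)\in H^3$, with a bound in terms of these norms.

b) If $T<\infty$ and Assumption \ref{boot} holds on $[0,T)$, then the $H^3$
solution extends beyond $T$.
\end{lemma}

\begin{proof}
In a), elliptic regularity first gives $u\in W^{2,4}$. Then
$\Delta h=D^2f-\tr A^2\in H^1$ and $\partial_\nu h=-S(u,u)$, so $h\in H^3$. Next
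$\nabla(c^2\si)=D^2u-A^T\nabla h\in H^1$. So $\si\in H^2$ and $u\in H^3$.

In b), $\La$ is bounded by \eqref{growth}, so it is enough to bound $q=\om/\rho$
in $H^2$. Here constants may depend on $T$, $\ep$ and the data. We have $Dq=0$,
and $\|A\|_\infty\le C\log(2+\|\nabla q\|_4)$ by \eqref{kato}. The inequality
$\frac d{dt}\|\nabla q\|_4\le C\|A\|_\infty\|\nabla q\|_4$ then bounds $\nabla q$
in $L^4$, and hence $u$ in $W^{2,4}$. Finally,
\[
\frac d{dt}\|\nabla^2q\|_2\le C\big(\|A\|_\infty\|\nabla^2q\|_2
+\|\nabla^2u\|_4\|\nabla q\|_4\big).
\]
So the $H^3$ norm is bounded, and the local existence theorem applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{first}]
Initially $\cM\le C_*\ep^2$. Suppose that Assumption \ref{boot} holds on $[0,T]$,
where $T\le c_0\ep^{-2}$. Choose $c_0$, depending on $K$, so that the exponential
in \eqref{growth} is at most $2$. Then $\La\le C_*$. By \eqref{recover} and the
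embedding $H^1\subset L^{p_*}$, we get $\cM\le C_*\ep^2$, with a constant
independent of $K$. Fix $K$ larger than twice these constants. Continuity and
Lemma \ref{cont} show that the solution and the bounds persist up to time
$c_0\ep^{-2}$. In the original units this is the first assertion.

For the second assertion, work in the original units and take
\[
\rho=1+k^{-1}\sin x^1,\qquad
u^1=\sqrt k\int_1^\rho\frac{\sqrt{\Pi'(s)}}s\,ds,\qquad u^2=\sin x^1
\]
at $t=0$. These data are $M$-prepared with $M$ independent of $k$. By uniqueness
the solution does not depend on $x^2$, and $(\rho,u^1)$ is a simple wave. Its
speed $\lambda=u^1+\sqrt k\,c$ satisfies
$\partial_t\lambda+\lambda\partial_1\lambda=0$. Initially
\[
\partial_1\lambda=\big(1+\tfrac12\Pi''(1)\big)k^{-1/2}\cos x^1+O(k^{-3/2}).
\]
So $\partial_1\lambda$ becomes infinite at a time $O(\sqrt k)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
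For 1), evaluate \eqref{second} at the balanced state. By \eqref{loworder},
\[
Du=2\xi_2,\qquad D^2u=6\xi_3,\qquad D^2f=\Gamma_1^2-2\Gamma_2 .
\]
The coefficients of $\tau,\tau^2,\tau^3$ in $d(\eta)=0$ are the conditions
\eqref{compat}. The bounds \eqref{size} and \eqref{low} give \eqref{prepared}, and
Lemma \ref{cont}a) shows that the state belongs to $H^3$.

For 2), the quantity $\ep\,\cI$ is comparable to the norm $\|Y\|_2$ of Proposition
\ref{imb}. So $\|Y(0)\|_2\le C_*\ep^2e^{-L}$. Since $L\le n+1$, we also have
$\delta\le\ep^2e^{-L}$ for small $\ep$. Suppose that Assumption \ref{boot} holds
on $[0,T]$, where $T\le c_0L\ep^{-2}$. If $c_0$ is small, depending on $K$, then
Propositions \ref{top} and \ref{imb} give
\begin{equation}\label{both}
\La\le C_*e^{L/(20p_*)},\qquad\|Y\|_2\le C\ep^2e^{-L/2}.
\end{equation}
The second bound is the asserted estimate for $\cI$. It remains to improve
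Assumption \ref{boot}.

Since $\|Y\|_{W^{2,4}}\le C\ep^2$, the Gagliardo--Nirenberg inequality gives
\begin{equation}\label{lip}
\|Y\|_{W^{1,\infty}}\le C\|Y\|_{W^{2,4}}^{4/5}\|Y\|_2^{1/5}\le C\ep^2e^{-L/10}.
\end{equation}
By \eqref{second} and \eqref{loworder},
\begin{align*}
D^2f&=\dive\nabla r+\big\{\Delta\hh_0+\tr A^2\big\},\\
D^2u&=\nabla\big(c^2(h)\si-c^2(\hh_0)\dive\xi_1\big)
+\big\{6\xi_3+2(\nabla\xi_1)^T\xi_2+A^T\nabla h\big\}.
\end{align*}
The terms in braces are at most $C_*\ep^2$ in $L^{p_*}$. Each of the other two
terms is a derivative of a function which, by \eqref{lip}, is at most
$C\ep^2e^{-L/10}$. Apply \eqref{interp} with $s=e^{-L/20}$, and use \eqref{both}:
\[
\|D^2f\|_{p_*}+\|D^2u\|_{p_*}\le C_*\ep^2
+C\ep^2\big(e^{-L/(20p_*)}+e^{-L/20}\big).
\]
There is an $L_0$, depending on $K$, such that the last term is at most $\ep^2$
for $L\ge L_0$. Then \eqref{recover} gives $\cM\le C_*\ep^2$, with a constant
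independent of $K$.

Fix $K$ larger than twice this constant, and at least as large as in the proof of
Theorem \ref{first}. For $L\ge L_0$, continuity and Lemma \ref{cont} complete the
argument. For $L<L_0$, decrease $c_0$ so that $[0,c_0L_0\ep^{-2}]$ lies in the
interval of Theorem \ref{first}. Assumption \ref{boot} holds there, and so does
\eqref{both}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
By part 1) of Theorem \ref{main} the data are prepared, and $\cI(0)=0$. Apply part
2) with $L=k^{1/24}$. This gives the time of existence and the first inequality.

In the rescaled units, $Du=2\xi_2-\nabla r$, and $\nabla r=O(\ep^3)$ in $L^\infty$
by \eqref{lip}. By \eqref{loworder}, $2\xi_2-N(\xi_1,\xi_1)$ is a tangent gradient
with divergence $2\Gamma_2=O(R^{-4})=O(\ep^3)$. By \eqref{null} and \eqref{low},
$N(\xi_1,\xi_1)=N(v,v)+O(\ep^3)$ in $W^{1,4}$. Since $N(v,v)=Q(v\cdot\nabla v)$,
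division by $\ep^2$ gives the second inequality.
\end{proof}

\appendix
\section{Known results and auxiliary estimates}

\emph{Local existence} (\cite{Sc}; \cite{Ma} for the torus). Let
$(\rho_0,u_0)\in H^3$ satisfy \eqref{compat}, and let $\rho_0$ take values in a
compact interval of positive densities on which $\Pi'>0$. Then \eqref{euler} has a
unique solution in $\bigcap_{j=0}^3C^j([0,T];H^{3-j})$. For fixed $k$, the time
$T>0$ depends only on that interval and on the $H^3$ norm.

\emph{Elliptic estimates.} The projections $P$ and $Q$ are bounded on $L^p$ for
$1<p<\infty$, uniformly for $p$ in compact sets. Let $\{e\}$ be a basis of the
finite-dimensional space of solenoidal fields with zero curl. If $y\cdot\nu=g$ on
$\partial\Om$, then
\begin{equation}\label{divcurl}
\|y\|_{W^{1,p}}\le C_p\Big(\|\dive y\|_p+\|\curl y\|_p+\|g\|_{W^{1,p}(\Om)}
+\sum_e\Big|\int y\cdot e\Big|\Big),
\end{equation}
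and $C_p\le Cp$ for $p\ge2$; see \cite{Y} and \cite{Su}. The corresponding
estimates hold in higher order Sobolev spaces. For solenoidal $v$ with curl $\om$
one also has \cite{Ka}
\begin{equation}\label{kato}
\|\nabla v\|_\infty\le C\big(1+\|v\|_2+\|\om\|_\infty\big)
\log\big(2+\|\om\|_{W^{1,4}}\big).
\end{equation}

\emph{Interpolation.} If $g\in H^1$ and $g=g_1+\dive G$, then for $0<s<1$ and
$2\le p<\infty$,
\begin{equation}\label{interp}
\|g\|_p\le C_p\big(\|g_1\|_p+s^{2/p}\|g\|_{H^1}+s^{-1}\|G\|_\infty\big).
\end{equation}
To see this for small $s$, mollify $g$ at scale $s$, using a partition of unity
and kernels supported in interior cones. The result differs from $g$ by at most
$Cs^{2/p}\|g\|_{H^1}$ in $L^p$. Its own norm is at most
$C(\|g_1\|_p+s^{-1}\|G\|_\infty)$. For the remaining $s$, use Sobolev's inequality.

\emph{Weak material derivatives.} The flow of an $H^3$ solution is bi-Lipschitz,
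and $D$ becomes $\partial_t$ in Lagrange coordinates. So Lipschitz functions of
$(t,x)$ are dense among those with $g,Dg\in L^q$. By density, \eqref{comm} and
\eqref{LQ} hold whenever $y,Dy\in L^q$, $1<q<\infty$. In particular $DQy$ exists
in $L^q$. This justifies the repeated differentiations in Lemma \ref{calculus}.

\emph{Regularization of \eqref{linear}.} On $L^2\times QL^2$ let
\[
\mathcal K(a,b)=(\dive b,\nabla a),\qquad
\mathcal B(a,b)=\big(ca+u\cdot b,\ Q(cb+au)\big).
\]
The operator $\mathcal K$ is skew-adjoint on the $H^1$ pairs with $b$ tangent, and
$\mathcal B$ preserves this domain. By \eqref{null},
\[
[\mathcal K,\mathcal B](a,b)=\big(\si a+b\cdot\nabla c,\ Q(a\nabla c+\Sigma b)\big).
\]
This commutator is bounded, because $u$ and $c$ are Lipschitz. For $U=(r/c,w)$,
the system \eqref{linear} says that $\partial_tU+\mathcal K\mathcal BU$ equals
$(F_1/c,F_2)$ plus a bounded operator applied to $U$. Let
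$\mathcal R_s=(1+s\mathcal K)^{-1}$. Then
\[
[\mathcal R_s,\mathcal K\mathcal B]
=-(1-\mathcal R_s)[\mathcal K,\mathcal B]\mathcal R_s ,
\]
which is uniformly bounded and tends to zero strongly as $s\to0$. So
$\mathcal R_sU$ gives solutions of \eqref{linear} with $DY\in L^\infty_tL^2_x$.
They converge to the given solution in $L^2_{t,x}$, and so do their sources. The
energy inequality of Lemma \ref{lin}a) passes to the limit.

\end{document}
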